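# Drift and displacement over arbitrary groups, via a Lipschitz centre in nonpositive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bochi and Navas proved that the drift of a cocycle of isometries of a Busemann space over a single map equals the infimal displacement of its continuous sections. We prove that, for finite-dimensional fibres, this holds over every finitely generated group, up to a factor depending only on the dimension. In particular, uniform sublinear drift always yields almost invariant sections. The factor cannot be omitted, and we compute it exactly for Euclidean fibres. For nilpotent groups we prove exact equality, simultaneously for all group elements and in any dimension. The main tool is a new equivariant Lipschitz centre. It also shows that every finite-dimensional complete Busemann space, in particular every Hadamard manifold, is an absolute Lipschitz retract.

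## 1. Introduction

### 1.1 Setting

Let a group $\Gamma$ act by homeomorphisms on a nonempty compact Hausdorff space $\Omega$. A *cocycle of isometries* of a metric space $X$ is a family of continuous maps $A^\gamma:\Omega\to\operatorname{Isom}(X)$ with
$$A^{\gamma\gamma'}(\omega)=A^\gamma(\gamma'\omega)A^{\gamma'}(\omega).$$
Continuity for the topology of pointwise convergence suffices. A *section* is a continuous map $\varphi:\Omega\to X$. Put
$$\ell_\varphi(\gamma)=\sup_{\omega}d\big(A^\gamma(\omega)\varphi(\omega),\varphi(\gamma\omega)\big).$$
This function is symmetric and subadditive, and changing $\varphi$ changes it by a bounded amount. For a finite symmetric generating set $S$, with word length $|\cdot|$, define
$$\operatorname{drift}_S(A)=\lim_{m\to\infty}\frac1m\max_{|\gamma|\le m}\ell_\varphi(\gamma),
\qquad
\operatorname{displ}_S(A)=\inf_\varphi\max_{s\in S}\ell_\varphi(s).$$
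The drift does not depend on $\varphi$, and subadditivity gives $\operatorname{drift}_S\le\operatorname{displ}_S$. The cocycle has *uniform sublinear drift* if $\operatorname{drift}_S=0$. It has *almost invariant sections* if $\operatorname{displ}_S=0$.

A *conical bicombing* on $X$ is a choice of constant-speed geodesics $\sigma(x,y,\cdot):[0,1]\to X$ from $x$ to $y$ such that
$$d\big(\sigma(x,y,t),\sigma(x',y',t)\big)\le(1-t)d(x,x')+t\,d(y,y').\tag{1}$$
Busemann spaces, CAT(0) spaces and normed spaces have one. We write $\dim_cX\le n$ if every compact subset of $X$ has covering dimension at most $n$. For CAT(0) spaces, $\dim_c$ is the usual geometric dimension [K].

### 1.2 Previous results

**Cocycles.** For Busemann fibres, Bochi and Navas [BN, Theorem A] proved that drift equals infimal displacement over a single continuous map. For virtually nilpotent $\Gamma$ they proved that $\operatorname{drift}_S=0$ implies $\operatorname{displ}_S=0$ [BN, Theorem E and §3]. Their proof averages over Følner sets, following de Cornulier, Tessera and Valette [CTV], so it needs amenability. Eynard-Bontemps and Navas [EN, Lemma 2.3] treated nonzero drift for abelian groups acting on Banach spaces.

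**Isometric actions.** When $\Omega$ is a point, $\operatorname{displ}_S$ and $\operatorname{drift}_S$ are the joint minimal displacement $L(S)$ and the asymptotic joint displacement $\ell(S)$ of Breuillard and Fujiwara [BF]. For symmetric spaces of noncompact type they proved
$$\ell(S)\ge c(X)\min\{L(S),L(S)^2\}.$$
Hou, Izeki, Ji, Karlsson and Wu [HIJKW, Proposition 6.1] recently proved that $\ell(S)=0$ if and only if $L(S)=0$ in every finite-dimensional complete CAT(0) space.

**Lipschitz extension.** Lang, Pavlović and Schroeder [LPS] proved that a Hadamard manifold is an absolute Lipschitz retract if it is negatively pinched, homogeneous, or two-dimensional. Lang and Schlichenmaier [LS] covered complete Busemann spaces of finite Nagata dimension. This includes three-dimensional manifolds, by Jørgensen–Lang [JL] and Papasoglu–Swenson [PS]. However, finite-dimensional CAT(0) spaces can have infinite Nagata dimension (see [St]). To my knowledge, the case of general Hadamard manifolds of dimension at least four has remained open.

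### 1.3 New results

In Theorems 1 and 2 and Corollary 3, $X$ is a nonempty complete metric space with a conical bicombing and $\dim_cX\le n$, where $n\ge1$. We set
$$C_n=8\,(5120M)^n,\qquad
M=\begin{cases}n+1&\text{if $X$ is CAT(0) or a proper Busemann space,}\\ 2^{8n^2}&\text{otherwise.}\end{cases}$$

**Theorem 1.** *For every group $\Gamma$ with a finite symmetric generating set $S$, every compact $\Gamma$-space $\Omega$, and every cocycle $A$ of isometries of $X$,*
$$\operatorname{drift}_S(A)\le\operatorname{displ}_S(A)\le C_n\operatorname{drift}_S(A).$$
*In particular, $A$ has almost invariant sections if and only if it has uniform sublinear drift.*

No amenability, local compactness or lower curvature bound is assumed. When $\Omega$ is a point, the theorem gives $L(S)\le C_n\ell(S)$. This makes the result of [HIJKW] quantitative and extends it beyond CAT(0). For symmetric $S$ it also replaces the quadratic bound of [BF] by a linear one.

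Let $\mathcal F$ be the set of real-valued functions on $X$ of the form
$$\sup_{i\in I}\big(d(\cdot,x_i)-a_i\big),\qquad x_i\in X,\ a_i\in\mathbb R.$$
Each is 1-Lipschitz and differs from $d(\cdot,o)$ by a bounded function, for any $o\in X$.

**Theorem 2 (Lipschitz centre).** *There is a map $c:\mathcal F\to X$ such that:*

1. *$c(d(\cdot,p))=p$ for all $p\in X$;*
2. *$c(f\circ J^{-1})=Jc(f)$ for every isometry $J$ of $X$;*
3. *$d(c(f),c(f'))\le C_n\|f-f'\|_\infty$.*

**Corollary 3.** *Every $L$-Lipschitz map from a subset of any metric space $Z$ into $X$ extends to a $C_nL$-Lipschitz map $Z\to X$. That is, $X$ is an absolute $C_n$-Lipschitz retract.*

Theorem 1 fails for infinite-dimensional Hilbert space (see [CTV] and [BF, §1.3]). Its constant must also grow with $n$. Let
$$\lambda_n=n\int_{S^{n-1}}|v_1|\,dv\sim\sqrt{2n/\pi},$$
where $dv$ is the uniform probability measure.

**Theorem 4.** *For Euclidean $X=\mathbb R^n$, the best constant in Theorem 1 is exactly $\lambda_n$. It cannot be lowered even for virtually abelian $\Gamma$, finite $\Omega$, and cocycles of translations.*

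For nilpotent groups there is no loss. Write $\tau(\gamma)=\lim_m\ell_\varphi(\gamma^m)/m$ for the drift of a single element. Then $\tau\le\ell_\varphi$ for every section $\varphi$.

**Theorem 5.** *Let $\Gamma$ be nilpotent, and let $A$ be a cocycle of isometries of a Busemann space of any dimension. For every finite $E\subset\Gamma$ and $\varepsilon>0$ there is a section $\varphi$ with*
$$\ell_\varphi(\gamma)\le\tau(\gamma)+\varepsilon\quad\text{for all }\gamma\in E.$$
*In particular, if $\Gamma$ is generated by $S$, then $\operatorname{displ}_S=\operatorname{drift}_S=\max_{s\in S}\tau(s)$.*

This contains Theorem E of [BN], and Theorem A of [BN] for homeomorphisms. In §7 we extend the approximation by rotation cocycles in [BN] to free groups, and show that it fails for $\mathbb Z^2$.

The true growth of the best constant for general fibres is not determined here. For CAT(0) spaces our bounds place it between $\lambda_n$ and $n^{O(n)}$.

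## 2. Two facts about convexity

Call $h:X\to\mathbb R$ *convex* if $h(\sigma(x,y,t))\le(1-t)h(x)+th(y)$ for all $x,y,t$. By (1), each function $d(\cdot,p)$ is convex. Nonnegative linear combinations and real-valued suprema of convex functions are convex. Hence every $f\in\mathcal F$ is convex.

**Jensen points.** Given $x_1,\dots,x_m$, put $z_1=x_1$ and $z_j=\sigma(z_{j-1},x_j,1/j)$. By induction, $z=z_m$ satisfies
$$h(z)\le\frac1m\sum_{i=1}^m h(x_i)\quad\text{for every convex }h.\tag{2}$$
We call $z$ a Jensen point of $x_1,\dots,x_m$.

**Moving towards a point.** Fix $y\in X$ and $t>0$. For $d(x,y)\ge t$ and $0\le u\le t$, let
$$R_y(x,u)=\sigma\big(x,y,u/d(x,y)\big).$$
This point is at distance $u$ from $x$ and at distance $d(x,y)-u$ from $y$. On this domain,
$$d\big(R_y(x,u),R_y(x',u')\big)\le d(x,x')+|u-u'|.\tag{3}$$
It suffices to check this for $u=u'$ and $D:=d(x,y)\le D':=d(x',y)$. Compare both points with $\sigma(x,y,u/D')$. By (1), their distance is at most
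$$\frac{u}{D'}(D'-D)+\Big(1-\frac u{D'}\Big)d(x,x')\le d(x,x').$$

## 3. Proof of Theorem 2

The minimum point of a convex function need not depend on the function in a Lipschitz way, because the function may be nearly flat there. We repeatedly add a correction that measures the farthest distance to the nearly flat region. This is a penalized version of the classical iteration of Chebyshev centres, which goes back to Brodskii and Milman. We show that each step at which the minimum is still not sharp accounts for one dimension of $X$.

### 3.1 The construction

Put
$$N=n+1,\qquad\kappa=\frac1{1024M},\qquad\theta_k=\kappa^{k-1}.$$
For a function $h$ bounded below, write $\bar h=h-\inf h$. Given $f\in\mathcal F$, set $f_0=f$, and for $k=1,\dots,N$ define
$$b_{k,y}(x)=d(x,y)-\frac4{\theta_k}\bar f_{k-1}(y),\qquad
g_k=\sup_{y\in X}b_{k,y},\qquad
f_k=f_{k-1}+\theta_kg_k.\tag{4}$$

We check by induction that this is well defined. Suppose $f_{k-1}\ge f$. Then $\bar f_{k-1}\ge d(\cdot,o)-a$ for some constant $a$. Since $4/\theta_k\ge1$ and $\bar f_{k-1}\ge0$, we get $b_{k,y}(x)\le d(x,o)+a$. So $g_k$ is finite, convex and 1-Lipschitz. Letting $y$ run through a minimizing sequence for $f_{k-1}$ gives
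$$g_k(x)+g_k(x')\ge d(x,x').\tag{5}$$
In particular $g_k\ge0$. Thus $f_k\ge f$, and $f_k$ is convex and Lipschitz.

### 3.2 The dimension argument

**Proposition 6.** *There is $k\le N$ with $\inf g_k=0$.*

*Proof.* Suppose instead that $r:=\min_{k\le N}\inf g_k>0$. Put
$$F=\bar f_N,\qquad\psi_{k,y}=g_k-b_{k,y}.$$
We use three properties.

- Each $\psi_{k,y}$ is nonnegative and 2-Lipschitz.
- For all $k$ and $x$, we have $\inf_y\psi_{k,y}(x)=0$.
- The function $F-\theta_k\psi_{k,y}$ is convex. Indeed, up to a constant it equals $f+\sum_{j\ne k}\theta_jg_j+\theta_kb_{k,y}$.

For $1\le k\le N+1$ let $t_k=16^{k-N}r/2$. Give the box $B_k=\prod_{j=k}^N[0,t_j]$ the $\ell^1$ metric. The box $B_{N+1}$ is a point.

By downward induction we construct 1-Lipschitz maps $q_k:B_k\to X$ with

**(a)** $F\circ q_k\le2\theta_kt_k$.

For $k\le N$ we also construct points $y_k$. Writing $\psi_k=\psi_{k,y_k}$, we require the following for all $u\in[0,t_k]$ and $w\in B_{k+1}$:

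**(b)** $d(q_k(u,w),q_{k+1}(w))\le t_k$;

**(c)** $\psi_k(q_k(0,w))\le t_k/8$ and $\psi_k(q_k(t_k,w))\ge7t_k/16$.

Since $\inf F=0$, there is a point $q_{N+1}$ satisfying (a). Suppose $q_{k+1}$ has been constructed. Write $\theta=\theta_k$, $t=t_k$ and $Q=q_{k+1}(B_{k+1})$. On $Q$ we have
$$0\le F\le\eta:=2\theta_{k+1}t_{k+1}=\frac{\theta t}{32M}.\tag{6}$$

*Step 1: there is $y$ with $\psi_{k,y}\le t/8$ on $Q$.*

First take $M=2^{8n^2}$. The box $B_{k+1}$ has at most $n$ sides, each of length at most $16^nt$. Divide each side into $n16^{n+1}$ equal intervals. The images of the centres of the resulting cells are points $x_1,\dots,x_m$ that are $t/32$-dense in $Q$, and
$$m\le(n16^{n+1})^n\le M.$$
Let $z$ be a Jensen point of $x_1,\dots,x_m$, and choose $y$ with $\theta\psi_{k,y}(z)\le\eta$. By (2) and (6),
$$-\eta\le(F-\theta\psi_{k,y})(z)\le\eta-\frac\theta m\sum_i\psi_{k,y}(x_i).$$
The summands are nonnegative, so each is at most $2M\eta/\theta=t/16$. Since $\psi_{k,y}$ is 2-Lipschitz, it is at most $t/8$ on $Q$.

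Now let $X$ be CAT(0) or proper Busemann, and take $M=n+1$. We use Helly's theorem in the following form [I, Theorem 1.1]. In a uniquely geodesic space with continuously varying geodesics and $\dim_c\le n$, finitely many convex sets have a common point whenever every $n+1$ or fewer of them do. In our two cases this extends to arbitrary families of closed bounded convex sets. For proper spaces this follows from compactness. In a complete CAT(0) space, any such family with the finite intersection property has a common point [Mo, Theorem 14].

The set $D=\{F\le\eta\}$ is closed, bounded and convex, and it contains $Q$. We claim that some $y$ satisfies $\theta\psi_{k,y}\le2(n+1)\eta$ on $D$. By (6), this gives $\psi_{k,y}\le t/16$ on $Q$.

Suppose not, and put $F_y=F-\theta\psi_{k,y}$. Then $F_y\le\eta$ on $D$, and for each $y$ there is $x_y\in D$ with $F_y(x_y)\le\eta-2(n+1)\eta$. Given any $n+1$ values of $y$, a Jensen point of the corresponding points $x_y$ lies in $D$ and satisfies $F_y\le-\eta$ for each of those values. By Helly's theorem, some $x\in D$ satisfies $F_y(x)\le-\eta$ for all $y$. But $\sup_yF_y(x)=F(x)\ge0$. This contradiction completes Step 1.

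*Step 2: move $Q$ towards $y$.*

Let $y_k=y$ be given by Step 1, and let $x\in Q$. Since $r\ge2t$,
$$b_{k,y}(x)=g_k(x)-\psi_k(x)\ge r-t/8\ge t.$$
By the definition of $b_{k,y}$, it follows that $d(x,y)\ge t$ and
$$f_{k-1}(y)-f_{k-1}(x)\le\bar f_{k-1}(y)\le\frac\theta4\,d(x,y).$$
For $0\le u\le t$ put $x(u)=R_y(x,u)$. Convexity gives $f_{k-1}(x(u))-f_{k-1}(x)\le\theta u/4$. Also $\sum_{j>k}\theta_j\le\theta/4$, and each $g_j$ is 1-Lipschitz. Therefore
$$F(x(u))-F(x)\le\theta\big(g_k(x(u))-g_k(x)\big)+\frac{\theta u}2.\tag{7}$$

Define $q_k(u,w)=R_y(q_{k+1}(w),u)$. This map is 1-Lipschitz by (3). Property (b) and the first half of (c) are immediate. By (6) and (7),
$$F(x(u))\le\eta+\tfrac32\theta t\le2\theta t,$$
which is (a).

Finally, $F(x(t))-F(x)\ge-\eta$, so (7) gives
$$g_k(x(t))-g_k(x)\ge-\frac t2-\frac\eta\theta\ge-\frac{9t}{16}.$$
On the other hand, $b_{k,y}(x(t))=b_{k,y}(x)-t$. Hence $\psi_k(x(t))\ge\psi_k(x)+7t/16\ge7t/16$. This proves (c) and completes the induction.

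*Step 3: the contradiction.*

By (b), the point $q_1(u_1,\dots,u_N)$ is within $\sum_{j<k}t_j\le t_k/15$ of $q_k(u_k,\dots,u_N)$. So by (c),
$$\psi_k\circ q_1\le\Big(\frac18+\frac2{15}\Big)t_k=\frac{62}{240}t_k\quad\text{on the face }u_k=0,$$
$$\psi_k\circ q_1\ge\Big(\frac7{16}-\frac2{15}\Big)t_k=\frac{73}{240}t_k\quad\text{on the face }u_k=t_k.$$
Thus opposite faces of the $N$-dimensional box $B_1$ have disjoint compact images.

The compact set $q_1(B_1)$ has dimension at most $n$. It therefore has arbitrarily fine finite open covers of multiplicity at most $n+1=N$. Pulling back a sufficiently fine one gives a finite open cover of $B_1$, of multiplicity at most $N$, in which no set meets two opposite faces. Lebesgue's covering theorem says that any finite open cover with the latter property has multiplicity at least $N+1$. This is a contradiction. ∎

### 3.3 The centre

Suppose $\inf g_k=0$. By (5), a minimizing sequence for $g_k$ is Cauchy. Its limit $p$ satisfies $g_k(p)=0$. By (5) and the 1-Lipschitz property, $g_k=d(\cdot,p)$.

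By (4), the equality $g_k(p)=0$ gives
$$\bar f_{k-1}\ge\frac{\theta_k}4\,d(\cdot,p).$$
So minimizing sequences for $f_{k-1}$ converge to $p$, and $\bar f_{k-1}(p)=0$. Consequently $\bar f_k=\bar f_{k-1}+\theta_kd(\cdot,p)$. If $k<N$, then (4) now gives $g_{k+1}(p)=0$.

By Proposition 6 and induction, **$g_N$ is the distance function from a point**. Define $c(f)$ to be that point.

If $f=d(\cdot,p)$, then $g_1(p)=0$, so $c(f)=p$. This is property 1. The formulas (4) involve only the metric and not the bicombing, so they commute with all isometries. This is property 2.

For property 3, run the construction on $f$ and $f'$, and put
$$\Delta_k=\sup(f_k-f'_k)-\inf(f_k-f'_k).$$
Then $\Delta_0\le2\|f-f'\|_\infty$. The number $\inf f_{k-1}-\inf f'_{k-1}$ lies between the infimum and the supremum of $f_{k-1}-f'_{k-1}$. So $\bar f_{k-1}-\bar f'_{k-1}$ takes values in a closed interval of length $\Delta_{k-1}$ containing $0$. By (4), $g_k-g'_k$ takes values in a closed interval of length $4\Delta_{k-1}/\theta_k$ containing $0$. Hence $\Delta_k\le5\Delta_{k-1}$, and
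$$d(c(f),c(f'))=\|g_N-g'_N\|_\infty\le\frac{4\Delta_n}{\theta_N}\le8\Big(\frac5\kappa\Big)^n\|f-f'\|_\infty=C_n\|f-f'\|_\infty.$$
This proves Theorem 2. ∎

## 4. Proofs of Theorem 1 and Corollary 3

The suprema below are modelled on the Rota–Strang construction of almost extremal norms and on McShane's extension formula.

**Proof of Theorem 1.** Fix $o\in X$ and $\lambda>\operatorname{drift}_S(A)$. Define
$$f_\omega(x)=\sup_{\gamma\in\Gamma}\Big(d\big(A^\gamma(\omega)x,o\big)-\lambda|\gamma|\Big).$$
There is a finite set $E\ni1$ such that $d(A^\gamma(\omega)o,o)\le\lambda|\gamma|$ for all $\omega$ and all $\gamma\notin E$. The term indexed by such a $\gamma$ is at most $d(x,o)$, which is the term indexed by $1$. Therefore
$$f_\omega=\max_{\gamma\in E}\Big(d\big(\cdot,A^\gamma(\omega)^{-1}o\big)-\lambda|\gamma|\Big)\in\mathcal F.$$
Since $A^\gamma(\omega)^{-1}=A^{\gamma^{-1}}(\gamma\omega)$, the map $\omega\mapsto f_\omega$ is continuous for the uniform distance. So $\varphi(\omega)=c(f_\omega)$ is a continuous section.

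For $s\in S$, the cocycle identity gives
$$f_{s\omega}\big(A^s(\omega)x\big)=\sup_\gamma\Big(d\big(A^{\gamma s}(\omega)x,o\big)-\lambda|\gamma|\Big).$$
As $|\gamma s|$ and $|\gamma|$ differ by at most $1$, we have $\|f_{s\omega}\circ A^s(\omega)-f_\omega\|_\infty\le\lambda$. Properties 2 and 3 of $c$ give
$$d\big(A^s(\omega)^{-1}\varphi(s\omega),\varphi(\omega)\big)\le C_n\lambda.$$
Thus $\operatorname{displ}_S(A)\le C_n\lambda$. Let $\lambda$ decrease to $\operatorname{drift}_S(A)$. ∎

**Proof of Corollary 3.** Let $Y\subset Z$ be nonempty, and let $u:Y\to X$ be $L$-Lipschitz. For $z\in Z$ put
$$f_z=\sup_{y\in Y}\big(d(\cdot,u(y))-L\,d(y,z)\big).$$
If $z\in Y$, then $f_z=d(\cdot,u(z))$. For all $z,z'$ we have $f_z\le f_{z'}+L\,d(z,z')$. Hence every $f_z$ is finite, and $\|f_z-f_{z'}\|_\infty\le L\,d(z,z')$. The map $z\mapsto c(f_z)$ is the required extension. ∎

## 5. Proof of Theorem 4

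**Upper bound.** The proof of Theorem 1 uses the centre only on finite maxima $f=\max_i(|\cdot-x_i|-a_i)$. On these we can use Steiner's formula instead. For a unit vector $v$ put
$$h_f(v)=\lim_{t\to\infty}\big(f(-tv)-t\big)=\max_i\big(\langle x_i,v\rangle-a_i\big),$$
and define
$$c_0(f)=n\int_{S^{n-1}}h_f(v)\,v\,dv.$$
The map $c_0$ commutes with orthogonal maps. It commutes with translations because $n\int\langle p,v\rangle v\,dv=p$. Also $\|h_f-h_{f'}\|_\infty\le\|f-f'\|_\infty$. Pairing with a unit vector gives $|c_0(f)-c_0(f')|\le\lambda_n\|f-f'\|_\infty$. So Theorem 1 holds with the constant $\lambda_n$.

**Lower bound.** Identify $X=\mathbb R^n$ with the linear functions in $C(S^{n-1})$. The least norm of a linear projection of $C(S^{n-1})$ onto $X$ is $\lambda_n$ [G, R].

Fix $0<\varepsilon<1$. There is a finite-dimensional subspace $Z\supset X$ such that every projection $Z\to X$ has norm at least $\lambda_n-\varepsilon$. Otherwise, a pointwise limit along a subnet of the finite-dimensional subspaces would be a projection of $C(S^{n-1})$ of norm at most $\lambda_n-\varepsilon$.

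Write $Z=X\oplus\mathbb R^m$, and let $B$ be its unit ball. Choose a finite set $W\subset B$, with rational $\mathbb R^m$-components, whose convex hull contains $(1-\varepsilon)B$. Rescale the basis $e_1,\dots,e_m$ of $\mathbb R^m$ so that these components are integral and each $(0,e_i)$ lies in $B$. Add the vectors $(0,e_i)$ to $W$.

For a large integer $R$ let $\Omega=\{0,\dots,R\}^m$, and regard $X\times\Omega$ as a subset of $Z$. For each $(v,k)\in W$ and each $\omega$ with $\omega,\omega+k\in\Omega$, define a bijection of $X\times\Omega$ as follows.

- If $k\ne0$, it exchanges $(x,\omega)$ and $(x+v,\omega+k)$ for all $x$.
- If $k=0$, it sends $(x,\omega)$ to $(x+v,\omega)$ for all $x$.

In both cases it fixes all other points. Let $S$ consist of these bijections and their inverses. The group $\Gamma=\langle S\rangle$ lies in $X^\Omega\rtimes\operatorname{Sym}(\Omega)$, so it is virtually abelian. The formula $\gamma(x,\omega)=(A^\gamma(\omega)x,\gamma\omega)$ defines a cocycle of translations.

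Each generator moves each point by at most $1$ in the norm of $Z$. Hence $|A^\gamma(\omega)0|\le|\gamma|+\operatorname{diam}_Z\Omega$, and $\operatorname{drift}_S(A)\le1$.

Suppose Theorem 1 holds for all these cocycles with a constant smaller than $L$. Then for every $R$ there is a section $\varphi_R$ with
$$\big|v-\big(\varphi_R(\omega+k)-\varphi_R(\omega)\big)\big|\le L\tag{8}$$
whenever $(v,k)\in W$ and $\omega,\omega+k\in\Omega$.

We linearize by averaging, in the manner of Lindenstrauss. Let $T_R:\mathbb R^m\to X$ be the linear map for which $T_Re_i$ is the average of $\varphi_R(\omega+e_i)-\varphi_R(\omega)$ over all admissible $\omega$. By (8), each of these differences has norm at most $L$. For fixed $k$, telescoping along a monotone lattice path shows that the average of $\varphi_R(\omega+k)-\varphi_R(\omega)$ is $T_Rk+O(1/R)$.

So a limit point $T$ of the maps $T_R$ satisfies $|v-Tk|\le L$ for all $(v,k)\in W$. The map $(v,k)\mapsto v-Tk$ is then a projection $Z\to X$ of norm at most $L/(1-\varepsilon)$. Thus $L\ge(1-\varepsilon)(\lambda_n-\varepsilon)$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

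## 6. Proof of Theorem 5

We combine the midpoint argument from the second proof of [BN, Theorem A] with a minimality argument.

The group acts on sections by $(\gamma\varphi)(\gamma\omega)=A^\gamma(\omega)\varphi(\omega)$. This action preserves the uniform distance $d_\infty$ and pointwise midpoints, and $\ell_\varphi(\gamma)=d_\infty(\gamma\varphi,\varphi)$.

Let $\mathcal L$ be the closure of the set of all $\ell_\varphi$ in $\mathbb R^\Gamma$, with the product topology. It suffices to prove that $\tau\in\mathcal L$.

Fix a section $\varphi_0$. The set $\{\ell\in\mathcal L:\ell\le\ell_{\varphi_0}\}$ is nonempty and compact. By Zorn's lemma it has a minimal element $\ell$ for the pointwise order. This function is symmetric and subadditive, and $\tau\le\ell\le\ell_{\varphi_0}$. Hence $\ell(\gamma^m)/m\to\tau(\gamma)$ for all $\gamma$.

Let $K$ be the set of elements all of whose conjugates have $\ell=0$. It is a normal subgroup, and $\ell$ is constant on its cosets.

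*Claim: if $z$ is central modulo $K$, then $\ell(z)=\tau(z)$.*

For a section $\varphi$, let $\varphi'$ be the pointwise midpoint of $\varphi$ and $z\varphi$. Busemann convexity gives
$$\ell_{\varphi'}(\gamma)\le\tfrac12\ell_\varphi(\gamma)+\tfrac12\ell_\varphi(z^{-1}\gamma z),\qquad
\ell_{\varphi'}(z)\le\tfrac12\ell_\varphi(z^2).$$
Let $\ell_\varphi$ tend to $\ell$ along a net. Pass to a subnet along which $\ell_{\varphi'}$ converges in $[0,\infty]^\Gamma$, say to $\ell'$. Since $\ell(z^{-1}\gamma z)=\ell(\gamma)$, we have $\ell'\le\ell$, and so $\ell'\in\mathcal L$. Minimality gives $\ell'=\ell$. Therefore $\ell(z)\le\ell(z^2)/2$. Applying this to all powers $z^{2^j}$ gives $\ell(z)\le\tau(z)$, proving the claim.

Suppose the nilpotent group $\Gamma/K$ is not abelian. Choose $a$ in its second centre but not in its centre, and $b$ not commuting with $a$. Then $z=[a,b]$ is central and nontrivial in $\Gamma/K$, and $z^{m^2}=[a^m,b^m]$ there. Thus
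$$\ell(z^{m^2})\le2m\big(\ell(a)+\ell(b)\big).$$
By the claim, $\ell(z)=\lim_m\ell(z^{m^2})/m^2=0$. Since $z$ is central in $\Gamma/K$, the definition of $K$ makes it trivial there, a contradiction.

So $\Gamma/K$ is abelian. The claim then applies to every element, and $\tau=\ell\in\mathcal L$. The last assertion of the theorem follows from $\max_S\tau\le\operatorname{drift}_S\le\operatorname{displ}_S$. ∎

## 7. From zero exponents to rotation cocycles

Let $G\subset\mathrm{GL}(d,\mathbb R)$ be an algebraic subgroup closed under transposition, and let $K=G\cap\mathrm O(d)$.

**Corollary 7.** *Let $\Gamma$ be any finitely generated group, and let $A$ be a continuous $G$-valued cocycle over a compact $\Gamma$-space with*
$$\max_{|\gamma|\le m}\sup_\omega\log\|A^\gamma(\omega)\|=o(m).$$

1. *For every $\varepsilon>0$ there is a continuous $U:\Omega\to G$ such that $U(s\omega)^{-1}A^s(\omega)U(\omega)$ is within $\varepsilon$ of $K$ for all $s\in S$ and $\omega\in\Omega$.*
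2. *If $\Gamma$ is free, then $A$ is a limit, uniformly on $S\times\Omega$, of cocycles cohomologous to $K$-valued cocycles.*

*Proof.* The deduction from almost invariant sections follows [BN]. The space $X=\{gg^T:g\in G\}\cong G/K$ is a complete totally geodesic submanifold of the positive definite matrices. It is contained in $G$ and closed under square roots [BH, Chapter II.10]. The group $G$ acts on it isometrically by $g\cdot P=gPg^T$.

The hypothesis also bounds the inverses of the matrices $A^\gamma(\omega)$, so the induced cocycle has zero drift. By Theorem 1, for each $\delta>0$ there is a section $\varphi$ such that
$$P=A^s(\omega)\varphi(\omega)A^s(\omega)^T\quad\text{and}\quad Q=\varphi(s\omega)$$
satisfy $e^{-\delta}P\le Q\le e^\delta P$ for all $s$ and $\omega$.

Put $U=\varphi^{1/2}$. The singular values of $U(s\omega)^{-1}A^s(\omega)U(\omega)$ lie in $[e^{-\delta/2},e^{\delta/2}]$. Polar decomposition gives part 1.

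For part 2, put
$$T=P^{-1/2}\big(P^{1/2}QP^{1/2}\big)^{1/2}P^{-1/2}\in G.$$
Then $T$ is symmetric and $TPT=Q$. Operator monotonicity of the square root gives $e^{-\delta/2}I\le T\le e^{\delta/2}I$.

We may take $S$ to consist of a free basis and its inverses. Define $\tilde A^s(\omega)=TA^s(\omega)$ on the basis, and extend it to a cocycle. The section $\varphi$ is invariant under $\tilde A$, so $U$ conjugates $\tilde A$ into $K$. As $\delta\to0$, we have $\tilde A\to A$. ∎

**Part 2 fails for $\mathbb Z^2$.** Let $\Omega$ be a point and $G=\mathrm{SL}(2,\mathbb C)$. Let the generators be the unipotent matrices acting on the Riemann sphere by $z\mapsto z+1$ and $z\mapsto z+i$. Norms grow linearly, so the hypothesis holds.

Any commuting pair $a,b$ in a conjugate of $\mathrm{SU}(2)$ lies in a conjugate of the diagonal circle group. The four points $0,\ a(0),\ a^2(0),\ b(0)$ then lie on a circle in the sphere. Since $0,1,2,i$ do not lie on a circle, such pairs cannot approximate the given one.

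Commuting isometries of $\mathbb H^3$ close to the given pair lift to commuting matrices close to it. So Theorem B of [BN] does not extend to abelian groups. This answers the question at the end of [BN, §3].
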